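\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathbb M}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\title{Fusion templates and the range of degree Tur\'an densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which real numbers are $\ell$-degree Tur\'an densities of finite families of $k$-uniform hypergraphs, as $k$ and $\ell$ vary. They are exactly the numbers in $[0,1)$ for which a lower bound with error $1/q$ can be certified in time polynomial in $q$. Each of them is the codegree Tur\'an density of a single $k$-graph for all sufficiently large $k$. In particular, $1/e$, $\pi/4$ and every Tur\'an density of a finite family are codegree densities of single hypergraphs.

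The main step is a structure theorem that holds for all fixed $1\le\ell<k$. One list of $2^{\mathrm{poly}(1/\varepsilon)}$ constructions contains an $\varepsilon$-optimal construction for every $\ell$-degree Tur\'an problem on $k$-graphs. The constructions come from finite objects that we call \emph{fusion templates}, which play the role that blow-ups play for ordinary Tur\'an density. It follows that the $\ell$-degree Tur\'an density of every finite family is computable.
\end{abstract}

\section{Introduction}

The \emph{Tur\'an density} $\pi(\F)$ of a family $\F$ of $k$-uniform hypergraphs, or $k$-graphs, is the limit of the largest edge density of an $\F$-free $k$-graph on $n$ vertices. Throughout, forbidden families are non-empty and their members have at least one edge. For graphs, every Tur\'an density has the form $1-1/r$. For $k\ge3$ few individual densities are known, and much work has gone into finding out which numbers can occur at all.

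The answers have grown steadily more complicated. Finite families can have irrational density \cite{BT,Pik}, algebraic density of arbitrarily large degree \cite{LP}, and transcendental density (a result of Li, Liu and Liu; see \cite{LLTuring}). Li and Liu \cite{LLTuring} showed that they can simulate Turing machines. In this paper we consider Tur\'an problems with a minimum degree condition and give an exact description of the numbers that occur.

\subsection{Degree Tur\'an spectra}

Let $1\le\ell<k$. The minimum $\ell$-degree $\delta_\ell(H)$ of a $k$-graph $H$ is the least number of edges containing an $\ell$-set of vertices. Let $\ex_\ell(n,\F)$ be its maximum over $\F$-free $k$-graphs on $n$ vertices. The \emph{$\ell$-degree Tur\'an density} is
\[
\pi_\ell(\F)=\lim_{n\to\infty}\frac{\ex_\ell(n,\F)}{\binom{n-\ell}{k-\ell}}.
\]
The limit exists by results of Mubayi and Zhao \cite{MZ} and Lo and Markstr\"om \cite{LM}. We have $\pi_1=\pi$, and $\pi_{k-1}$ is called the \emph{codegree density}. As in \cite{ADLY}, we denote by $\Pi^k_\ell$, $\Pi^k_{\ell,\mathrm{fin}}$ and $\Pi^k_{\ell,\infty}$ the sets of values of $\pi_\ell$ on single $k$-graphs, finite families and arbitrary families.

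Arbitrary families are now understood: $\Pi^k_{\ell,\infty}=[0,1)$ whenever $\ell\ge2$ \cite{GPRS2,LLSpec,LZ}. For finite families, Gao, Pikhurko, Rong and Sun \cite{GPRS1} realized every rational in $[0,1)$ as a codegree density, and Tang and Zhou \cite{TZ} extended this to $\ell>k/2$. For single $k$-graphs, Ai, Ding, Liu and Yang \cite{ADLY} used tree suspensions to obtain algebraic numbers of unbounded degree when $k\ge3$ and either $\ell=1$ or $k/2\le\ell\le k-2$. They asked whether the same holds for codegree, and more broadly how the whole spectrum is organized. Xiao and Yang \cite{XY} answered the first question by showing that, for $k\ge3$, every real number field is generated by elements of $\Pi^k_\ell$ close to $1$.

These results all exhibit numbers in a spectrum. To describe the spectra we also need to know which numbers are excluded, and this requires a structure theorem for near-extremal hypergraphs.

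\subsection{Finitely many constructions}

For $\ell=1$ such a theorem is classical. Every Tur\'an problem is solved up to an error $\varepsilon$ by the blow-ups of a bounded hypergraph; see Brown and Simonovits \cite{BS}. For $\ell\ge2$ a blow-up is useless, because two copies of one vertex lie in no edge. One has to give degenerate $\ell$-sets new links without creating a forbidden hypergraph. Random sampling \cite{LM,MZ} still gives upper bounds that converge to $\pi_\ell(\F)$, but it does not say when they are close to the limit. Our first theorem supplies the matching constructions.

\begin{theorem}\label{thm:list}
For every $k\ge2$ there is $K$ such that the following holds for all $1\le\ell<k$ and $0<\varepsilon<1/2$. There is a list of at most $2^{\varepsilon^{-K}}$ sequences of $k$-graphs, with orders tending to infinity in each sequence, such that for every family $\F$ of $k$-graphs some sequence on the list consists of $\F$-free $k$-graphs $H$ with
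\[
\delta_\ell(H)\ge(\pi_\ell(\F)-\varepsilon)\binom{|V(H)|-\ell}{k-\ell}.
\]
\end{theorem}

Each sequence is described by a table of size polynomial in $1/\varepsilon$, from which one can check both its degree and that it is $\F$-free. Call a real number $\alpha$ \emph{certifiable} if there is a nondeterministic algorithm which, given a positive integer $q$, runs in time polynomial in $q$, outputs a rational number at most $\alpha$ on every branch, and outputs a number at least $\alpha-1/q$ on some branch.

\begin{theorem}\label{thm:compute}
There is an algorithm which, given $1\le\ell<k$, a finite family $\F$ of $k$-graphs and a rational $\varepsilon>0$, computes $\pi_\ell(\F)$ with error at most $\varepsilon$. Moreover, $\pi_\ell(\F)$ is certifiable.
\end{theorem}

\subsection{The range of degree Tur\'an densities}

Certifiability turns out to be the only restriction, even for a single forbidden hypergraph.

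\begin{theorem}\label{thm:main}
Fix $s\ge1$. The following are equivalent for a real number $\alpha$.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item $\alpha\in\Pi^k_{\ell,\mathrm{fin}}$ for some $1\le\ell<k$.
\item $\alpha\in[0,1)$ and $\alpha$ is certifiable.
\item $\alpha\in\Pi^k_{k-s}$ for all sufficiently large $k$.
\end{enumerate}
\end{theorem}

The threshold for $k$ in (iii) depends on $\alpha$ and $s$. The case $s=1$ shows that single codegree densities are universal.

\begin{corollary}
Each of the following numbers is the codegree density of a single $k$-graph for all sufficiently large $k$: every Tur\'an density or $\ell$-degree Tur\'an density of a finite family, in any uniformity, and every number in $[0,1)$ that can be computed with error $2^{-j}$ in time $2^{O(j)}$.
\end{corollary}

The second class includes $1/e$, $\pi/4$, $\log 2$ and Euler's constant. To our knowledge, no transcendental codegree density of a finite family has appeared before.

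\subsection{Proof sketch}

A limit of extremal hypergraphs is described by a measurable function of independent random variables. We store these variables at abstract \emph{nodes}. To get a finite description, we want to use the same node many times. Setting two variables equal is not allowed, since the forbidden hypergraphs are excluded only almost surely. We can, however, let the two variables approach each other and take a limit. An edge that reads only one of them does not notice. An edge that reads both suffers a \emph{collision}, and afterwards it is governed by a new function of some fresh variables. We call this operation a fusion.

Fresh nodes have to be fused in turn, so the process need not end. The heart of the proof is an order of fusions in which every edge suffers boundedly many collisions, however large the hypergraph is. We split the vertices into parts and label each node by the parts on which it depends. Fresh nodes whose label has grown are fused at random, which preserves degrees. The remaining fresh nodes are fused by a rigid rule, which ensures termination. In the end only boundedly many functions on boundedly many nodes remain.

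For the converse, we first write a certifiable number as the maximum density of a relation in a class of structures defined by local conditions. We then build coloured host hypergraphs in which every vertex carries such a structure, and in which neighbourhoods reveal all its relations. A hypergraph whose codegree is too large cannot be placed in a host, even locally and in a partite form, once two of its root sets receive different colours. A product construction forces two different colours and yields a single forbidden hypergraph.

Several ingredients come from earlier work. Austin and Tao \cite{AT} used exchangeable arrays to study hereditary hypergraph properties. Dyadic structures are forced by density conditions in the work of Cooper, Kr\'al' and Martins \cite{CKM}, and computations are encoded in Tur\'an problems in \cite{LLTuring}. Lin and Zhou \cite{LZ} turn Lagrangians into degrees by choosing links independently. Categorical products, edge expansions and bounded certificates for vertex colours are used by Xiao and Yang \cite{XY}.

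\section{Fusion templates: Proofs of Theorems \ref{thm:list} and \ref{thm:compute}}

In this section $1\le\ell<k$ are fixed and $s=k-\ell$. Implied constants depend only on $k$ and can be computed from it.

\subsection{The definition of templates}

A \emph{pattern} is a sequence $P=((a_1,j_1),\dots,(a_r,j_r))$ of distinct pairs of positive integers such that $\{a_1,\dots,a_r\}=[p]$ for some $p<r$. We call the $j_i$ its \emph{indices}. A \emph{history} is a sequence of patterns formed as follows. The empty history $\varnothing$ has $2^k$ \emph{positions}, the subsets of $[k]$. If $h$ is a history with $r$ positions and $P$ is as above, then $hP$ is a history with $p+2^p$ positions, the elements and the subsets of $[p]$. Positions are always listed in a fixed order. A history has \emph{order at most $C$} if it has at most $C$ patterns and all their indices are at most $C$.

A \emph{record} over a set $W$ of nodes is a pair $(h,\mathbf w)$, where $h$ is a history and $\mathbf w$ is a tuple of distinct nodes, one for each position of $h$. If $V$ is linearly ordered, the \emph{initial record} of a $k$-set $\{v_1<\dots<v_k\}\subseteq V$ has empty history and has the node $\{v_i:i\in B\}$ in position $B$.

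\begin{defn}[Fusions]
A \emph{fusion} is an injection $W\to W'\times\N$, written $w\mapsto(\bar w,j(w))$. It creates a \emph{fresh node} $\langle B\rangle$ for every finite $B\subseteq W'$, and it acts on a record $(h,(w_1,\dots,w_r))$ as follows.

If $\bar w_1,\dots,\bar w_r$ are distinct, the record becomes $(h,(\bar w_1,\dots,\bar w_r))$. Otherwise the record \emph{collides}. Let $z_1,\dots,z_p$ be the distinct nodes among the $\bar w_i$ in order of first appearance, write $\bar w_i=z_{a_i}$, and let $P=((a_i,j(w_i)))_{i\le r}$. The new record has history $hP$. It has $z_a$ in position $a\in[p]$ and $\langle\{z_a:a\in B\}\rangle$ in position $B\subseteq[p]$.
\end{defn}

To measure degrees, we keep track of the positions that belong to an $\ell$-set. A \emph{marking} of $\varnothing$ is obtained by choosing an $\ell$-set $S\subseteq[k]$ and \emph{pinning} the positions $B\subseteq S$. Suppose that $h$ is marked, and that in the pattern $P$ an equality $a_i=a_{i'}$ with $i\ne i'$ holds only for pinned $i,i'$. Then $hP$ is marked by pinning the elements and the subsets of $\{a_i:i\text{ is pinned}\}$. Positions that are not pinned are \emph{free}.

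\begin{defn}[Templates]
A \emph{template} of order $C$ and size $q$ is a $\{0,1\}$-valued function $\Theta$ on the records over $[q]$ whose history has order at most $C$. We put $\Theta(h,\mathbf z)=0$ if $h$ has larger order or $\mathbf z$ has a repeated entry.

The \emph{degree} of $\Theta$ is the minimum of $\mathbb E\,\Theta(h,\mathbf z)$ over all marked histories $h$ of order at most $C$ and all choices of distinct pinned entries. Here the free entries are independent and uniform in $[q]$.

We say that $\Theta$ \emph{generates} a $k$-graph $H$ if, for some ordering of $V(H)$, some finite sequence of fusions followed by an injection of the nodes in use into $[q]$ takes the initial record of every edge of $H$ to a record with $\Theta=1$.
\end{defn}

If $\Theta$ generates $H$, then it generates every subgraph of $H$.

\begin{theorem}\label{thm:template}
There are positive integers $C,q_0$ and a rational $c>0$, computable from $k$, such that the following hold for all $q\ge q_0$.
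\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item For every family $\F$, some template of order $C$ and size $q$ has degree at least $\pi_\ell(\F)-q^{-c}$ and generates no member of $\F$.
\item Every template of order $C$, size $q$ and degree $\beta$ generates $k$-graphs $H$ of arbitrarily large order $n$ with $\delta_\ell(H)\ge(\beta-q^{-c})\binom{n-\ell}{s}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:list} and \ref{thm:compute}]
Choose $q\ge q_0$, polynomial in $1/\varepsilon$, with $q^{-c}\le\varepsilon/2$. A template is a table with $q^{O(1)}$ entries. Taking one sequence from (b) for each template and applying (a) proves Theorem~\ref{thm:list}.

We next show how to decide whether $\Theta$ generates a given $F$. Restrict every fusion to the nodes in the records of the edges of $F$. Fusions that identify no two nodes merely rename them and can be omitted. At most $C|E(F)|$ fusions cause a collision, and each creates boundedly many nodes. Every other fusion lowers the number of nodes. Indices matter only in colliding records, where they are at most $C$. Thus we can compute from $F$ a finite list of all possible final families of records, up to renaming. It remains to try all injections of their nodes into $[q]$. For fixed $F$ this takes time polynomial in $q$, as does computing the degree.

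By Theorem~\ref{thm:template}, the largest degree of a template generating no member of $\F$ is within $\varepsilon/2$ of $\pi_\ell(\F)$, and we can find it by exhaustive search. For certifiability, guess a template. If it generates no member of $\F$, output its degree minus $\varepsilon/2$, and otherwise output $0$.
\end{proof}

\subsection{From extremal hypergraphs to templates}

A \emph{uniform array} is a family $U=(U_B)$ of independent uniform variables in $[0,1]$, indexed by the finite subsets of $\N$. For a Borel function $f$, let $f[U]$ be the array whose entry at a tuple $(i_1,\dots,i_p)$ of distinct positive integers is $f((U_{\{i_a:a\in B\}})_{B\subseteq[p]})$. A random array indexed by such tuples, with entries in a standard Borel space, is \emph{exchangeable} if its law is invariant under permutations of $\N$. We use the theorems of Aldous, Hoover and Kallenberg in the following form \cite[Theorems 7.22 and 7.28]{Kal}.

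\begin{proposition}\label{prop:AHK}
Every exchangeable array has the law of some $f[U]$. If $f[U]$ and $f'[U]$ have the same law and $U'$ is a uniform array independent of $U$, then there is a uniform array of the form $\widetilde U=g[U,U']$ such that $f[U]=f'[\widetilde U]$ almost surely.
\end{proposition}

It follows that representations can be extended. Suppose that $(X,Y)$ is exchangeable and $X$ has the law of $f[U]$. Represent $(X,Y)$ as $(f'[U],f''[U])$ and choose $\widetilde U$ as above. Then $(f[U],f''[\widetilde U])$ represents $(X,Y)$ in terms of $U$ and $U'$, and it retains the given representation of $X$.

The next lemma attaches a function $f_h$ to each history. Give the nodes independent uniform values in $[0,1]$, and let the \emph{bit} of a record $(h,\mathbf w)$ be $f_h$ evaluated at the values of $\mathbf w$. A finite family of records is \emph{null} if almost surely at least one of its bits is $0$.

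\begin{lemma}\label{lem:limit}
Let $\alpha=\pi_\ell(\F)$. There are $\{0,1\}$-valued Borel functions $f_h$ such that
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item for every $F\in\F$ and every ordering of $V(F)$, the initial records of the edges form a null family;
\item every fusion takes null families to null families;
\item for every marked history $h$, the conditional expectation of $f_h$ given its pinned variables is almost surely at least $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
All limits of laws below are weak limits along one fixed non-principal ultrafilter. They exist by compactness.

Let $H_n$ be an $\F$-free $k$-graph attaining $\ex_\ell(n,\F)$, and sample vertices $v_1,v_2,\dots$ independently and uniformly. The indicators of the events $\{v_{i_1},\dots,v_{i_k}\}\in E(H_n)$ form an exchangeable array. Let $f_\varnothing$ represent its limit. Any fixed number of sampled vertices are distinct with probability tending to $1$, so (i) holds.

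Let $\xi_1,\xi_2,\dots$ be independent and uniform in $[0,1]$. Given these, let $\xi^t_{i,j}$ ($i,j\in\N$) be independent, with $\xi^t_{i,j}$ uniform in the dyadic interval of length $2^{-t}$ containing $\xi_i$. Once $f_h$ is defined, put
\[
Y^t_{h,P}(i_1,\dots,i_p)=f_h\bigl(\xi^t_{i_{a_1},j_1},\dots,\xi^t_{i_{a_r},j_r}\bigr)
\]
for every pattern $P=((a_1,j_1),\dots,(a_r,j_r))$ that can follow $h$.

We define the functions by induction on the number of patterns. Let $\Lambda_d$ be the limit, as $t\to\infty$, of the joint law of $(\xi_i)$ and all $Y^t_{h,P}$ in which $h$ has fewer than $d$ patterns. It is exchangeable and has $\Lambda_{d-1}$ as a marginal. Take independent uniform arrays $U^0,U^1,\dots$ and represent $\Lambda_0$ by $\xi_i=U^0_{\{i\}}$. Extend the representation of $\Lambda_{d-1}$ to a representation of $\Lambda_d$ that uses $U^0,\dots,U^d$. By a measure isomorphism fixed in advance, code all the variables $U^0_B,U^1_B,\dots$ as one uniform variable $\zeta_B$, omitting $U^0_B$ when $|B|=1$. The limit of $Y^t_{h,P}(i_1,\dots,i_p)$ is then represented by a function of $\xi_{i_1},\dots,\xi_{i_p}$ and the $\zeta_B$ with $B\subseteq\{i_1,\dots,i_p\}$. This function is $f_{hP}$.

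For (ii), take a null family and a fusion, and identify the relevant elements of $W'$ with positive integers. Give the node $w$ the value $\xi^t_{\bar w,j(w)}$. These values have an absolutely continuous joint law, so some bit is $0$ almost surely. The bit of a colliding record is an entry of some $Y^t_{h,P}$. By martingale convergence, the bit of any other record equals $f_h(\xi_{\bar w_1},\dots,\xi_{\bar w_r})$ with probability tending to $1$. The law of $(\xi_i)$ does not depend on $t$, so bounded Borel functions of it can be approximated in $L^1$ by continuous functions, uniformly in $t$. We may therefore pass to the limit. The limiting bits are those of the new records, where $\bar w$ has value $\xi_{\bar w}$ and $\langle B\rangle$ has value $\zeta_B$. This proves (ii).

We prove (iii) by induction. Let $hP$ be marked. Take $M$ entries of $Y^t_{h,P}$ whose tuples agree in the pinned elements of $[p]$ and are otherwise disjoint. The pinned arguments of $f_h$ have an absolutely continuous joint law, and its free arguments are independent uniform variables. Given the pinned arguments, the $M$ entries are therefore independent with mean at least $\alpha$. By Hoeffding's inequality, their average is below $\alpha-\delta$ with probability at most $e^{-2\delta^2M}$, and this bound passes to the limit. In the representation, the $M$ entries are conditionally independent given the pinned variables of $f_{hP}$, and their common mean is the conditional expectation in (iii). Letting $M\to\infty$ and then $\delta\to0$ gives the claim. The same argument with $H_n$ handles the empty history.
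\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:template}\textup{(a)}]
The constant $C$ will come from Lemma~\ref{lem:bounded}. Give the elements of $[q]$ independent uniform values, and let $\Theta$ assign to each record its bit. By (i) and (ii), almost surely $\Theta$ generates no member of $\F$. Fix a marked history and distinct pinned entries, and condition on their values. By (iii), the average of $\Theta$ over the free entries has expectation at least $\alpha-O(1/q)$. Changing one further value changes this average by $O(1/q)$. By McDiarmid's inequality, it is below $\alpha-q^{-1/3}$ with probability $\exp(-\Omega(q^{1/3}))$. A union bound over the $q^{O(1)}$ choices completes the proof.
\end{proof}

\subsection{Bounding the number of collisions}

Fix an integer $m$. A \emph{base} is a set of \emph{basic nodes} $w$, each with a \emph{label} $I(w)\subseteq[m]$. For a set $B$ of nodes, $I(B)$ is the union of their labels. The \emph{closure} of a base is obtained by repeatedly adding formal \emph{terms}
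\[
[J,g,B],\qquad J\subseteq[m],\quad g\ge1,\quad B\text{ a finite set of nodes with }I(B)\subseteq J.
\]
This term has label $J$ and \emph{generation} $g$, and the members of $B$ are its \emph{constituents}. A label-preserving map of basic nodes extends to terms by substitution. A record \emph{over a base} is a record over its closure. If $V$ is an ordered set split into $m$ intervals, its \emph{initial base} consists of its subsets of size at most $k$, each labelled by the set of intervals it meets.

\begin{defn}[Rounds]
Let $u,u'$ be distinct basic nodes with the same label $J$. The \emph{round} merging them, said to have label $J$, is the following sequence of fusions $\phi_0,\phi_1,\dots$.

The fusion $\phi_0$ substitutes $u$ for $u'$ throughout the closure. Each fibre of this substitution is finite, and its members receive the indices $1,2,\dots$.

For $g\ge1$, consider the fresh nodes $\langle B\rangle$ created by $\phi_{g-1}$. Those with $I(B)\not\subseteq J$ join the base, with label $J\cup I(B)$. The fusion $\phi_g$ sends each of the others to $([J,g,B],2)$, and it sends each node $w$ in the closure of the enlarged base to $(w,1)$.
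\end{defn}

A record that does not collide at $\phi_g$ gets no fresh node from it, and so is unchanged for the rest of the round. For $g\ge1$, a record can collide at $\phi_g$ only if it contained a term of generation $g$ before the round. Hence every record settles after finitely many fusions. Call a record \emph{legal} if it arises from an initial record by finitely many rounds and injective label-preserving renamings of its basic nodes.

\begin{lemma}\label{lem:bounded}
There is $C$, computable from $k$ and independent of $m$, such that every legal record has a history of order at most $C$ and has at most $C$ entries. Its labels have size at most $k$, its terms have generation at most $C$, and it contains the constituents of each of its terms.
\end{lemma}

\begin{proof}
A record acquires $\langle B\rangle$ only when it contains $B$, so it always contains the constituents of its terms. It follows that the record collides at $\phi_0$ exactly when it contains both $u$ and $u'$. Call such a round \emph{active}. The label of an active round already occurs in the record. Thus all labels stay inside the set of at most $k$ intervals met by the original $k$-set.

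By induction on $p$, all terms have generation less than $p$ before the $p$th active round. Indeed, the record can then collide only at $\phi_0,\dots,\phi_{p-1}$, so it acquires only terms of generation at most $p$. A collision replaces $r$ entries by at most $r+2^r$ entries. Therefore the number of entries after $p$ active rounds is bounded by a computable function of $k$ and $p$.

Let $n_i$ be the number of basic entries whose label has size $i$. An active round with label $J$ lowers $n_{|J|}$ by one, and all basic nodes that it creates have labels strictly containing $J$. So $(n_0,\dots,n_k)$ decreases lexicographically in active rounds, and it is unchanged otherwise. The lexicographically decreasing sequences obeying the size bounds above form a finitely branching tree with no infinite branch. By K\"onig's lemma the tree is finite, and we can compute its height by searching it.

This bounds the numbers of active rounds, patterns and entries, and the generations. Finally, the size of a fibre of $\phi_0$ over a term is bounded in terms of the number of its iterated constituents. This bounds the indices.
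\end{proof}

\subsection{From templates to hypergraphs}

Call a node \emph{small} if its label has size at most $k$, it has at most $C$ iterated constituents, and all generations in it are at most $C$. Legal records contain only small nodes. Let $\B_N$ be the base consisting of the nodes $(I,x)$ with $I\subseteq[m]$, $|I|\le k$ and $x\in[N]$. The node $(I,x)$ has label $I$ and \emph{address} $x$. For $N\ge m$, there are $N^{O(1)}$ small nodes and $N^{O(1)}$ legal records over $\B_N$.

A \emph{stage} from a finite base to $\B_N$ is the following random procedure. Treat the labels $J$ of size at most $k$ in a fixed order of non-decreasing size. Give each current basic node with label $J$ an independent uniform address in $[N]$. While two of them have the same address, merge them by a round. Then rename the survivor with address $x$ as $(J,x)$. New basic nodes have larger labels, so they are treated later in the stage.

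To keep the base finite, we stop each round after $\phi_C$. We also discard $\langle B\rangle$ unless $B$ consists of at most $C$ small nodes and $|J\cup I(B)|\le k$. By Lemma~\ref{lem:bounded}, this does not affect legal records. The order of the merges, the survivors and the numbering of fibres are chosen by fixed rules, where a choice concerning nodes with label $I$ depends only on nodes with labels contained in $I$.

A \emph{test} over $\B_N$ consists of a legal record, a marking of its history and a set $I_0\subseteq[m]$ of size at most $k$. We require that the pinned entries are exactly those with label contained in $I_0$, and that all free entries are basic. A \emph{sample} of the test is obtained by replacing the addresses of the free entries by independent uniform elements of $[N]$.

A test over an initial base consists of an $\ell$-set $S$ and $s$ intervals that do not meet $S$. Here $I_0$ is the set of intervals meeting $S$. A sample is the initial record of $S\cup Y$, where $Y$ has one uniform vertex from each of the $s$ intervals, and its pinned entries are the subsets of $S$.

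If $\Psi$ is a $\{0,1\}$-valued function on legal records, its \emph{value} on a test is its expectation on a sample. Samples with a repeated entry count as $0$.

\begin{lemma}\label{lem:stage}
Let $N\ge m$ be large in terms of $k$. Let $\B$ be either $\B_{2N}$ or an initial base whose intervals have size $N$. Suppose that $\Psi$ has value at least $\beta$ on every test over $\B_N$. Then some outcome $\sigma$ of a stage from $\B$ to $\B_N$ is such that $\Psi\circ\sigma$ has value at least $\beta-3N^{-1/8}$ on every test over $\B$.
\end{lemma}

\begin{proof}
Fix a test over $\B$, and condition on the addresses drawn by all nodes with label contained in $I_0$. This determines the rounds with such labels, and their effect on the pinned entries.

Follow a sample with distinct entries through the stage. In a round with label $J\subseteq I_0$, each free entry is alone in its fibre. So collisions involve only pinned entries, and their patterns are the same for all samples. A new entry $\langle B\rangle$ has label inside $I_0$ if all members of $B$ are pinned. Otherwise it becomes a basic node with label not inside $I_0$. This agrees with the rule for markings. In a round with label $J\not\subseteq I_0$, the pinned entries are unaffected, and there is no collision unless two free entries have drawn the same address. Thus there is a fixed test $T$ over $\B_N$ with the following property: if the free entries draw distinct addresses, then the sample becomes the sample of $T$ with these addresses.

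Put $M=\lceil N^{1/2}\rceil$ and $\delta=N^{-1/8}$. Follow $M$ independent samples one after another, revealing the addresses of their free entries only when needed. Call a sample \emph{clean} if its original free entries differ from each other and from those of earlier samples, and each address it draws differs from all addresses revealed before. We abandon a sample as soon as this fails.

While a sample is clean, none of its free entries belonged to an earlier sample at the same moment of the stage. This is true at the start. It survives renaming because the address drawn is new. It survives the creation of a free entry $\langle B\rangle$ because $B$ contains a free entry. Hence each address that we reveal for a clean sample is uniform and independent of the past.

Given the earlier samples, we can therefore couple the next one with a sample of $T$ so that, with probability $1-O(M/N)$, it is clean and becomes that sample of $T$. So it is clean and satisfies $\Psi\circ\sigma=1$ with conditional probability at least $\beta-\delta$. By the Azuma--Hoeffding inequality, the average of $\Psi\circ\sigma$ over the $M$ samples is below $\beta-2\delta$ with probability at most $e^{-2\delta^2M}$.

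On the other hand, fix $\sigma$ for which the value on our test is below $\beta-3\delta$. Then that average is below $\beta-2\delta$ with probability at least $1/2$. So such outcomes $\sigma$ have total probability at most $2e^{-2N^{1/4}}$. There are $N^{O(1)}$ tests, and the union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:template}\textup{(b)}]
Let $m=\lfloor q^{c'}\rfloor$, where $c'=c'(k)>0$ is so small that there are at most $q^{1/3}$ small nodes over $\B_m$. Map these nodes independently and uniformly to $[q]$, and let $\Psi_0$ be the pullback of $\Theta$. The map is injective with probability at least $1-q^{-1/3}$.

Fix a test over $\B_m$ and condition on distinct images of its pinned entries. The value of $\Psi_0$ on this test has expectation at least $\beta-O(1/m)$. It depends on $O(m)$ further images, each of which can change it by $O(1/m)$. By McDiarmid's inequality and a union bound, there is an injective map for which $\Psi_0$ has value at least $\beta-m^{-1/8}$ on every test.

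Let $t$ be arbitrary, and let $V$ consist of $m$ intervals of size $2^tm$. Applying Lemma~\ref{lem:stage} from right to left, we choose stages
\[
\text{initial base of }V\ \longrightarrow\ \B_{2^tm}\ \longrightarrow\ \cdots\ \longrightarrow\ \B_{2m}\ \longrightarrow\ \B_m .
\]
Let $H$ consist of the $k$-subsets of $V$ whose final record has $\Psi_0=1$. Then $\Theta$ generates $H$. Every test over the initial base has value at least
\[
\beta-m^{-1/8}-3\sum_{j\ge0}(2^jm)^{-1/8}=\beta-O(m^{-1/8}).
\]
For any $\ell$-set $S$, all but an $O(1/m)$ proportion of the $s$-sets outside $S$ meet $s$ distinct intervals disjoint from $S$. So the normalized minimum $\ell$-degree of $H$ is at least $\beta-O(m^{-1/8})$. Taking $c=c'/9$ and $q_0$ large completes the proof.
\end{proof}

\section{Single forbidden hypergraphs: Proof of Theorem \ref{thm:main}}

Clearly (iii) implies (i). Since $\pi_\ell(\F)\le\pi(\F)<1$, Theorem~\ref{thm:compute} shows that (i) implies (ii). A single edge has density $0$, so it remains to prove (iii) for a certifiable $\alpha\in(0,1)$. Positive certifiable numbers have certifiable $s$th roots, and increasing rational affine maps preserve certifiability. Put $\gamma=\alpha^{1/s}$ and $r=k-s+1$. We will construct an $r$-graph with codegree density $\gamma$ and then enlarge its edges.

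\subsection{Certifiable numbers as maximum densities}

A \emph{structure} is a finite non-empty set with finitely many relations. The \emph{density} of a relation is the probability that it holds on a uniformly random tuple. Given structures $\M_1,\M_2,\dots$ with a common signature and an integer $v$, call a structure \emph{locally standard} if every set of at most $v$ of its elements can be mapped into some $\M_D$ so that all relations and their negations are preserved. The map need not be injective.

\begin{lemma}\label{lem:structures}
Let $\gamma'\in(0,1)$ be certifiable. There are integers $v,m$ and structures $\M_D$ with relations of arity at most $v$, including symmetric $6$-ary relations $Q_1,\dots,Q_m$, such that
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item the density of each $Q_i$ in $\M_D$ tends to $\gamma'$ as $D\to\infty$;
\item in every locally standard structure, the average density of $Q_1,\dots,Q_m$ is at most $\gamma'$.
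\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma'=\gamma_0+\kappa\beta$, where $\gamma_0,\kappa$ are rational, $0<2002\kappa<\min\{\gamma',1-\gamma'\}$ and $\beta\in[1,2)$. Then $\beta$ is certifiable. Call a sequence $e_1,\dots,e_j$ of \emph{digits} from $\{7,\dots,14\}$ \emph{accepted} if, on input $8^j$, the algorithm for $\beta$ outputs a number at least $\sum_{i\le j}e_i8^{-i}$ on some branch. For an accepted sequence this sum is at most $\beta$. The numbers $\beta_j=(\lfloor8^j\beta\rfloor-1)/8^j$ are the partial sums of an infinite digit sequence, which we call the \emph{true} sequence. All its initial segments are accepted, and $\beta_j\to\beta$.

Encode $e_1,\dots,e_j$ by a word whose positions are the strings in $\{0,1\}^j$ in lexicographic order. The letter at $x$ is $e_i$, where $i$ is the last coordinate with $x_i=1$, and the letter at the zero string is blank. The words of accepted sequences form a language in NP. We apply Fagin's theorem \cite{Fag} in Leivant's normal form \cite{EGG,Lei}. It gives a universal first-order sentence $\varphi$, using equality, successor, first, last, the letter predicates and some auxiliary relations, such that a word belongs to the language exactly when the auxiliary relations can be chosen to satisfy $\varphi$. Fix such a choice for each initial segment of the true sequence.

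\medskip\noindent\emph{The structures.}
Begin with the set $\{0,1\}^D$. For a pair $p=(x,y)$, let $\lambda(p)$ be the first coordinate in which $x$ and $y$ differ, with $\lambda(p)=\infty$ if $x=y$. Include relations expressing
\[
\lambda(p)\le\lambda(p'),\qquad\lambda(p)=1,\qquad\lambda(p)=\infty,\qquad\lambda(p')=\lambda(p)+1<\infty .
\]
For finite $\lambda(p)$, include relations giving the true digit $e_{\lambda(p)}$ and the bit $z_{\lambda(p)}$ of a further element $z$. Also, for each relation symbol $R$ of $\varphi$, including equality, include the relation ``$R$ holds for the prefixes of length $\lambda(p)$ of $z_1,z_2,\dots$''. For three pairs $p,p',p''$ define
\begin{align*}
\mathrm{gain}&=e_{\lambda(p)}\one[\lambda(p)=\lambda(p')=\lambda(p'')<\infty],\\
\mathrm{loss}&=1-2\cdot\one[\lambda(p)=1]+\one[\lambda(p')>\lambda(p)]-2\cdot\one[\lambda(p')=\lambda(p)+1<\infty],
\end{align*}
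and put $\psi=\mathrm{gain}-500\,\mathrm{loss}$. Then $|\psi|\le2000$, and for six independent uniform elements $\mathbb E\psi=\beta_D-500\cdot4^{-D}$.

Let $\omega$ be the average of $\gamma_0+\kappa\psi$ over all orderings of the six elements. It takes values in $[0,1]$, and these have a common denominator $m$ independent of $D$. The universe of $\M_D$ is $\{0,1\}^D\times\Z_m$, and the relations above ignore the second coordinate. Let $Q_i$ hold on six elements if $i$ plus the sum of their second coordinates is congruent modulo $m$ to one of $1,\dots,m\omega$. This gives (i). Exactly $m\omega$ of the $Q_i$ hold on each tuple. So for (ii) it suffices to prove that $\mathbb E\psi\le\beta$ in every locally standard structure.

\medskip\noindent\emph{Locally standard structures.}
Each fact about $\M_D$ used below involves boundedly many elements, and we take $v$ large enough for all of them to transfer. The pairs are totally preordered, and we call the classes \emph{levels}. Let $w_\lambda$ be the probability that a random pair has level $\lambda$, and $t_\lambda$ the probability that its level is greater. The first level, or the successor of a level, may be absent. In that case its probability is $0$.

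For a finite level $\lambda$, the pairs of greater level form an equivalence relation. If level $\lambda+1$ is present, it consists of the equivalent pairs whose bits at that level differ. Hence $w_{\lambda+1}\le t_\lambda/2$, and similarly $w_1\le1/2$. So all summands are non-negative in
\[
\Delta:=\mathbb E\,\mathrm{loss}=(1-2w_1)+\sum_{\lambda\text{ finite}}w_\lambda(t_\lambda-2w_{\lambda+1}).
\]

Starting from the first level and taking successors as long as possible, we obtain levels $1,\dots,J$, where $J\ge0$. They precede all other levels. They carry digits $e_1,\dots,e_J$ and give each element $J$ bits. A pair has level $j\le J$ exactly when its bits first differ in coordinate $j$.

We claim that $e_1,\dots,e_j$ is accepted if all $2^j$ prefixes of length $j$ occur. In $\M_D$, the relations successor, first and last and the letters at level $i$ are determined by fixed rules from the bits and the digit at level $i$ and the relations at level $i-1$. For example, $y$ succeeds $x$ at level $i$ exactly when either they agree before coordinate $i$ and $(x_i,y_i)=(0,1)$, or $y$ succeeds $x$ at level $i-1$ and $(x_i,y_i)=(1,0)$. These rules transfer. By induction, the prefixes of length $j$ therefore form the word of $e_1,\dots,e_j$. The auxiliary relations are well defined on prefixes and satisfy the universal sentence $\varphi$. This proves the claim.

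\medskip\noindent\emph{The estimate.}
Put $w_0=1$ and $w_{J+1}=0$. For $0\le j\le J+1$, write $t_j=1-w_1-\dots-w_j$ and $u_j=2^jt_j$. Then $1=u_0\le u_1\le\cdots$ and $u_{J+1}\ge2$. Let $h\ge1$ be least with $u_h>1+2^{-h}$. If a prefix of length $j\le J$ is missing, then $t_j\ge1/(2^j-1)$ by the Cauchy--Schwarz inequality, so $j\ge h$. The claim now gives $\sum_{j<h}e_j8^{-j}\le\beta$.

For $1\le j<h$ we have $u_j\le3/2$ and $w_j=2^{-j}(2u_{j-1}-u_j)$, so $2^{-j-1}\le w_j\le2^{-j}u_j$. Hence, for $1\le j\le h$,
\[
\Delta\ge\sum_{i=1}^jw_{i-1}(t_{i-1}-2w_i)=\sum_{i=1}^jw_{i-1}2^{1-i}(u_i-u_{i-1})\ge4^{-j}(u_j-1).
\]
In particular, $\Delta\ge8^{-h}$. Since $u^3\le1+5(u-1)$ on $[1,3/2]$ and $t_{h-1}\le3\cdot2^{-h}$, we obtain
\[
\mathbb E\,\mathrm{gain}\le\sum_{j=1}^{h-1}e_j8^{-j}u_j^3+14t_{h-1}^3
\le\beta+70\Delta\sum_{j\ge1}2^{-j}+378\cdot8^{-h}\le\beta+500\Delta .
\]
Thus $\mathbb E\psi\le\beta$.
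\end{proof}

\subsection{The host hypergraphs}

There are arbitrarily large integers $a$ for which $b=\lceil\gamma a\rceil$ is arbitrarily close to $\gamma a$. We can therefore fix $a$ so that $b\le a-5$ and
\begin{equation}\label{eq:mu}
\mu:=\frac{1-\gamma-(b-\gamma a)}{a-b}\qquad\text{satisfies}\qquad\mu\cdot\min\{a,\,2(a-b)-5\}>1-\gamma .
\end{equation}
Indeed, along such integers the product tends to $\min\{1,2(1-\gamma)\}$. Elements of $\Z_a$ are called \emph{colours}. For each set $E$ of at most five colours, fix two $b$-sets $N_0(E),N_1(E)\subseteq\Z_a\setminus E$ with smallest possible intersection. At least $\min\{a,2(a-b)-5\}$ colours lie outside this intersection.

Apply Lemma~\ref{lem:structures} with $\gamma'=\gamma a/(a-3)$. Fix a finite set of \emph{tags}, so large that $v$ random tags are distinct with probability at least $1-1/a$.

A \emph{host} is an $r$-graph determined by an integer $D$, a colouring of the vertices, and a point $\xi(z,x)\in\M_D$ and a tag $\tau(z,x)$ for each ordered pair of vertices. Its edges are specified by a finite list of \emph{instructions}. Each instruction has a \emph{profile} $P$, a multiset of colours, most of which are copies of two \emph{padding colours}. The instruction governs the $r$-sets whose multiset of colours contains $P$. Monochromatic $r$-sets are non-edges, and every other $r$-set governed by no instruction is an edge.

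\begin{enumerate}[label=(I\arabic*)]
\item Let $\Lambda$ be obtained from the complete graph with all loops on $\Z_a$ in one of two ways. Either restrict the neighbourhood of one colour to a $b$-set, or restrict the neighbourhoods of two colours $d_0,d_1$ to $N_0(\{d_0,d_1\})$ and $N_1(\{d_0,d_1\})$. For every such $\Lambda$ and every two padding colours there is a profile $P$ of size $r-2$, consisting only of padding. An $r$-set with colours $P+d+d'$ is an edge exactly when $dd'\in\Lambda$.
\end{enumerate}

The other profiles have size $r-1$. An $r$-set $T\cup\{u\}$ in which $T$ has colours $P$ is a non-edge if the colour of $u$ occurs in $P$. Otherwise $T$ and $u$ are determined by the $r$-set, and the following rules apply. There is one instruction for every choice of the data mentioned.

\begin{enumerate}[label=(I\arabic*),resume]
\item The set $T$ consists of padding and a $v$-set $A$ of a third colour. We have an edge exactly when $\tau(u,\cdot)$ is injective on $A$.
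\item The set $T$ consists of padding, vertices $y$ and $z$, and a monochromatic set $A$ of size $1$ or $v$. These use a set $E$ of five distinct colours. Equip $A$ with the tags $\tau(y,\cdot)$ and with the relations pulled back along $\xi(z,\cdot)$. The instruction specifies an isomorphism-invariant property of such tagged structures. Let $i\in\{0,1\}$ be its truth value on $A$. We have an edge exactly when the colour of $u$ lies in $N_i(E)$.
\item The set $T$ consists of six vertices $x_1,\dots,x_6$ of a colour $d$ and padding of colours $d+1,d+2$. The instruction specifies $i\in[m]$. We have an edge exactly when $Q_i(\xi(u,x_1),\dots,\xi(u,x_6))$ holds.
\end{enumerate}

The number of instructions does not depend on $r$ or $D$. Give the $i$th instruction $iL_0$ copies of its first padding colour and fill its profile with the second, where $L_0$ is large in terms of $v$ and $s$. Regard the monochromatic multisets of size $r$ as profiles too. For all sufficiently large $r$, any two profiles then share fewer than $r-2s-3$ elements. In particular, no $r$-set is governed twice. Fix such an $r$.

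\begin{lemma}\label{lem:host}
For every $\varepsilon>0$ there are hosts of arbitrarily large order $n$ with the following property. Every $(r-1)$-set $T$ has a set $N^*(T)$ of at least $(\gamma-\varepsilon)n$ other vertices such that $T\cup Y$ is a clique for every $s$-set $Y\subseteq N^*(T)$.
\end{lemma}

\begin{proof}
Take $D$ large and equal colour classes, and choose all points and tags independently and uniformly. At most one profile $P$ can be completed by adding $s$ vertices to $T$, since two such profiles would share at least $r-2s-3$ elements. If there is none, take all other vertices. If $T$ has fewer vertices of some colour than $P$ does, take the other vertices that do not have this colour.

Suppose that $T$ has colours $P+d$, with $P$ as in (I1). The neighbourhood of $d$ in $\Lambda$ contains $b$ colours spanning a complete graph with all loops. Take the vertices outside $T$ with these colours.

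In the remaining cases $T$ has colours $P$, and we take its neighbourhood. Its neighbours avoid the colours of $P$, so every governed $r$-subset of $T\cup Y$ contains $T$ and is an edge. The expected proportion of neighbours is at least $(1-3/a)(1-1/a)\ge\gamma$ in (I2), and it is $b/a\ge\gamma$ in (I3). In (I4) it tends to $(1-3/a)\gamma'=\gamma$ as $D\to\infty$. Different vertices are neighbours independently, so Hoeffding's inequality and a union bound complete the proof.
\end{proof}

\subsection{A local obstruction}

For an $r$-graph $H$, let $\widehat H$ be the $r$-partite $r$-graph on $V(H)\times[r]$ whose edges are the sets $\{(x_1,1),\dots,(x_r,r)\}$ with $\{x_1,\dots,x_r\}\in E(H)$. Thus the vertices of an edge of $H$ can be \emph{placed} in the $r$ parts in any order. We write $N_H(T)$ for the neighbourhood of an $(r-1)$-set $T$.

\begin{lemma}\label{lem:local}
There is a constant $K$ such that the following holds for every $\varepsilon>0$ and all sufficiently large $n$. Let $H$ be an $n$-vertex $r$-graph with $\delta_{r-1}(H)\ge(\gamma+\varepsilon)n$, and let $X,X'$ be disjoint $r$-sets of vertices. Then there is a set $R\supseteq X\cup X'$ of size at most $K$ such that no embedding of $\widehat{H[R]}$ into a host gives all of $X\times[r-1]$ one colour and all of $X'\times[r-1]$ another.
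\end{lemma}

\begin{proof}
It suffices to exclude one fixed pair of distinct colours $c,c'$, since we can take the union of the resulting sets. Call an embedding with these colours \emph{rooted}. Suppose that every set $R\supseteq X\cup X'$ of size at most a large constant $K'$ has a rooted embedding.

We say that a statement is \emph{forced} if there is a bounded set of vertices such that the statement holds in every rooted embedding of every $R$ containing this set. All bounds below are independent of $H$, $n$, $\varepsilon$ and $K'$, and we combine only boundedly many forced statements at a time. So, for large $K'$, the statements that we combine hold together in some rooted embedding.

\medskip\noindent\emph{Step 1: colours in the last part.}
For a $b$-set $N$ of colours, consider the instruction (I1) with padding colours $c,c'$ in which the neighbourhood of $c$ is restricted to $N$. Choose $T_N\subseteq X\cup X'$ with colours $P+c$. If $u\in N_H(T_N)$, then $(u,r)$ is forced to have a colour in $N$. Let $L(u)$ be the intersection of all $N$ with $u\in N_H(T_N)$, or $\Z_a$ if there are none. It is non-empty. Put $U_d=\{u:L(u)=\{d\}\}$.

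For every $N$, at least $\gamma n$ vertices $u$ satisfy $L(u)\subseteq N$. If $u\notin U_d$, then $L(u)$ contains a colour other than $d$. Averaging over the $b$-sets containing $d$ gives
\[
\gamma n\le|U_d|+\frac{b-1}{a-1}(n-|U_d|),
\]
that is, $|U_d|\ge\mu n$. Together with \eqref{eq:mu}, this has the following consequence.
\begin{enumerate}[label=$(*)$]
\item For every $(r-1)$-set $T$ and every set $E$ of at most five colours, $N_H(T)$ meets some $U_d$ with $d\notin N_0(E)\cap N_1(E)$.
\end{enumerate}

\noindent\emph{Step 2: colours in the other parts.}
Let $x\notin X\cup X'$, and let $d_0\ne d_1$ be colours. Consider the instruction (I1) for $d_0,d_1$ with padding colours $c,c'$, and choose its padding in $X\cup X'$. Apply $(*)$ with $E=\{d_0,d_1\}$ to the padding together with $x$, and place the resulting neighbour in part $r$. For some $i\in\{0,1\}$, this excludes the colour $d_i$ from all $(x,j)$ with $j<r$. After doing this for all pairs of colours, only one colour remains. So a single colour $\chi(x)$ is forced on all $(x,j)$ with $j<r$. For $x\in X\cup X'$ this holds by definition. Put $V_d=\chi^{-1}(d)$.

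Replace one vertex of $T_N\cap X$ by a vertex of $U_c\setminus(X\cup X')$, placed in part $r$. Every neighbour $x$ of the resulting set has $\chi(x)\in N$. The averaging in Step 1 now gives $|V_d|\ge\mu n$ for all $d$. We can therefore find padding with any prescribed forced colours, using the sets $V_d$ for the first $r-1$ parts and the sets $U_d$ for the last.

\medskip\noindent\emph{Step 3: structures.}
Fix a vertex $z$ and a colour $d\ne\chi(z)$. Let $A\subseteq V_d$ be a $v$-set. A bijection $j:A\to[v]$ and a rooted embedding define a structure on $A$, by pulling back along
\[
x\longmapsto\xi\bigl((z,v+1),(x,j(x))\bigr).
\]
We claim that this structure is forced and does not depend on $j$.

Add padding to $A$ as in (I2), with $\chi(z)$ as one of the padding colours and with one padding vertex intended for part $r$. Let $y$ be a neighbour of the resulting set. Then $\chi(y)\notin\{d,\chi(z)\}$, and for every $j$ the tags $\tau((y,v+2),(x,j(x)))$ with $x\in A$ are forced to be distinct.

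Now take any instruction (I3) for the colours of $y$, $z$ and $A$. Place $z$ in part $v+1$, place $y$ in part $v+2$, and place $A$, or one vertex of $A$, according to $j$. Fill the other parts below $r$ with padding. The underlying $(r-1)$-set of $H$ can be chosen independently of $j$. The neighbour given by $(*)$ excludes one truth value of the property, for all $j$ at once. Hence the tag of each $x\in A$ and the isomorphism type of the tagged structure on $A$ are forced and independent of $j$. Since the tags are distinct, they identify the vertices, and the claim follows.

Two $v$-sets can be placed so that their common vertices lie in the same parts. Their forced structures therefore agree on the intersection. We obtain a structure $\M_{z,d}$ on all of $V_d$, and it is locally standard by construction.

\medskip\noindent\emph{Step 4: counting.}
For $d\in\Z_a$ and $i\in[m]$, fix padding for the instruction (I4), with one vertex intended for part $r$. Add six further distinct vertices $x_1,\dots,x_6\in V_d$, and let $z$ be a neighbour of the resulting set. Place the six vertices in the first six parts and $z$ in part $v+1$. We see that $\chi(z)\notin\{d,d+1,d+2\}$ and that $Q_i(x_1,\dots,x_6)$ holds in $\M_{z,d}$.

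Average over the six vertices and over $i$. The excluded tuples form an $O(1/n)$ proportion of $V_d^6$, so Lemma~\ref{lem:structures}(ii) gives
\[
(\gamma+\varepsilon)n\le\gamma'\bigl(n-|V_d|-|V_{d+1}|-|V_{d+2}|\bigr)+O(1).
\]
Averaging over $d$ yields $(\gamma+\varepsilon)n\le\gamma'(1-3/a)n+O(1)=\gamma n+O(1)$, a contradiction.
\end{proof}

\subsection{The forbidden hypergraph}

A \emph{gadget} is an $r$-graph $G$ with disjoint ordered $r$-sets $X_1,\dots,X_r$ of vertices that has the following property. Whenever an embedding of $\widehat G$ into a host makes each set $X_i\times[r-1]$ monochromatic, all these sets have the same colour. Let $G_1,\dots,G_t$ list all gadgets on at most $r^2K$ vertices, repeating one if necessary so that $t\ge2$. Applying Lemma~\ref{lem:local} to all pairs shows that, in an $r$-graph $H$ as in that lemma, any $r$ disjoint ordered $r$-sets extend to a copy of some $G_p$.

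Let $L$ be large, and let $Z$ be the complete $r$-partite $r$-graph with classes $\{i\}\times[L]$ for $i\in[r]$. We define an $r$-graph $F$. Start with the vertex set $V(Z)^t$, and include every $r$-set that projects onto an edge of $Z$ in each coordinate. Then make the following choices in all possible ways:
\begin{itemize}[itemsep=0pt]
\item a coordinate $p\in[t]$;
\item an $r$-subset $X_i$ of the $i$th class of $Z$, in increasing order, for each $i\in[r]$;
\item points $w_1,\dots,w_{r-1}\in V(Z)^{[t]\setminus\{p\}}$, any two of which differ in every coordinate.
\end{itemize}
For each choice attach a copy of $\widehat{G_p}$. For $x\in X_1\cup\dots\cup X_r$ and $j<r$, identify its vertex $(x,j)$ with the point of $V(Z)^t$ that equals $x$ in coordinate $p$ and $w_j$ elsewhere. All its other vertices are new.

\begin{lemma}\label{lem:single}
No host contains $F$. For every $\varepsilon>0$ and all sufficiently large $n$, there is a homomorphism from $F$ to every $n$-vertex $r$-graph $H$ with $\delta_{r-1}(H)\ge(\gamma+\varepsilon)n$.
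\end{lemma}

\begin{proof}
An embedding into a host colours $V(Z)^t=[r]^t\times[L]^t$. By the product Ramsey theorem, there are $r$-sets $L_1,\dots,L_t\subseteq[L]$ such that on $[r]^t\times\prod_pL_p$ the colour depends only on the element of $[r]^t$. This colouring of $[r]^t$ is not constant, since a host has no monochromatic edge. So two elements $\mathbf i,\mathbf i'\in[r]^t$ that differ in just one coordinate $p$ have different colours. Take $X_i=\{i\}\times L_p$, and choose $w_1,\dots,w_{r-1}$ in $\prod_{p'\ne p}(\{i_{p'}\}\times L_{p'})$. The corresponding copy of $\widehat{G_p}$ contradicts the definition of a gadget.

Now consider $H$. By Erd\H{o}s's theorem \cite{Erd}, it contains an arbitrarily large complete $r$-partite $r$-graph. Each choice of one $r$-set from every class extends to a copy of some $G_p$. By the product Ramsey theorem, there is a copy of $Z$ in which the same $p$ works for all choices. Map $V(Z)^t$ to this copy by coordinate $p$. The map extends to each attached $\widehat{G_p}$ through the projection $\widehat{G_p}\to G_p$.

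For an attached $\widehat{G_{p'}}$ with $p'\ne p$, all identified vertices in part $j<r$ have been sent to the $p$th coordinate of $w_j$. Send the whole of part $j$ there. These $r-1$ images are distinct, so we can send part $r$ to any vertex in their neighbourhood. This completes the homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F^+$ be the $k$-graph obtained by adding $s-1$ new vertices to each edge of $F$. Put $\ell=r-1=k-s$. We show that $\pi_\ell(F^+)=\gamma^s=\alpha$.

Take a host from Lemma~\ref{lem:host} and form the $k$-graph of its $k$-vertex cliques. Its minimum $\ell$-degree is at least $\binom{\lfloor(\gamma-\varepsilon)n\rfloor}{s}$. It is $F^+$-free because the host is $F$-free. Hence $\pi_\ell(F^+)\ge\alpha$.

Conversely, let $H$ be a large $n$-vertex $k$-graph with $\delta_\ell(H)\ge(\alpha+\varepsilon)\binom{n-\ell}{s}$. The $r$-sets contained in edges of $H$ form an $r$-graph with minimum codegree at least $(\gamma+\varepsilon')n$, for some $\varepsilon'>0$ independent of $n$. By Lemma~\ref{lem:single}, $F$ has a homomorphism to this $r$-graph, and it extends to a homomorphism from $F^+$ to $H$. So the finite family of homomorphic images of $F^+$ has $\ell$-degree density at most $\alpha$. Blowing up the members of a finite family does not change this density \cite{LM}, and $F^+$ lies in a blow-up of each of its images. Therefore $\pi_\ell(F^+)\le\alpha$; see also \cite[Lemma 2.1]{XY}.
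\end{proof}

\section{Concluding remarks}

Theorems~\ref{thm:list} and~\ref{thm:compute} hold in each fixed uniformity, whereas Theorem~\ref{thm:main} determines the union of the spectra over all uniformities. It does not determine an individual spectrum $\Pi^k_\ell$. Our hosts need a separate profile for every instruction, and the number of instructions depends on the algorithm certifying $\alpha$. Some dependence is to be expected. For fixed $k$, a template with error $\varepsilon$ has at most $\varepsilon^{-K}$ entries, where $K$ does not depend on the forbidden family, while a certifiable number may use certificates of any polynomial length. Numbers that are easy to compute meet no such obstacle.

\begin{problem}
Is every polynomial-time computable number in $[0,1)$ the codegree density of a single $3$-graph?
\end{problem}

By Theorem~\ref{thm:main}, a finite family can always be replaced by one hypergraph with the same codegree density if the uniformity is allowed to grow. We do not know whether the growth is necessary.

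\begin{problem}
Is $\Pi^k_\ell=\Pi^k_{\ell,\mathrm{fin}}$ for all $2\le\ell<k$?
\end{problem}

Finally, our bound on the number of collisions comes from K\"onig's lemma, so the exponent in Theorem~\ref{thm:list} grows extremely fast with $k$. It would be interesting to find its true order of growth.

\end{document}
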